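\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The cubic half-wave equation on the plane]{Modified scattering and infinite cascades for the cubic half-wave equation on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic half-wave equation on $\R^2$, with either sign of the nonlinearity. Small, smooth and localized data give global solutions that decay like $t^{-1/2}$. In each direction their radiation field follows, in the time $\log t$, a solution of the cubic Szeg\H{o} equation on the line. We also construct modified wave operators. These produce smooth solutions with arbitrarily small data such that $\|u(t)\|_{H^\sigma}\simeq(\log t)^{2\sigma-1}$ for every $\sigma>1/2$.
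\end{abstract}
\maketitle

\section{Introduction}

This paper determines the long time behavior of small solutions of
\begin{equation}\label{HW}
(i\partial_t-|\nabla|)u=\kappa|u|^2u,\qquad x\in\R^2,\qquad \kappa\in\{1,-1\}.
\end{equation}
We show that they are global and are governed by a resonant system, and that this system can drive energy to arbitrarily high frequencies. The sign $\kappa$ plays no role in the proofs. The growth of Sobolev norms is of most interest in the defocusing case $\kappa=1$.

\subsection{Motivation and background}

Equation \eqref{HW} is critical in two ways. Its scaling preserves $\dot H^{1/2}$, which is the level of the conserved energy. Moreover, free waves in the plane decay like $t^{-1/2}$, so that the potential $|u|^2$ just fails to be integrable in time. For the Cauchy theory of half-wave equations on $\R^d$ we refer to Bellazzini, Georgiev and Visciglia \cite{BGV} and to Hidano and Wang \cite{HW}. Space-time estimates give small global solutions for powers above $1+2/(d-1)$, and \eqref{HW} is exactly the endpoint. To our knowledge, the asymptotic behavior of small solutions of \eqref{HW} was unknown, and so was their global existence in the absence of symmetry.

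A second question goes back to Bourgain \cite{Bo}: can a defocusing dispersive equation have solutions that are unbounded in a Sobolev space above the energy? For the cubic Schr\"odinger equation, growth by an arbitrary finite factor on $\T^2$ was obtained in \cite{CKSTT}. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} then found unbounded orbits on $\R\times\T^d$, $d\ge2$. Their idea is that one dispersive direction removes the nonresonant interactions for all time, while the resonant ones survive with strength $1/t$. Hani and Thomann \cite{HT} extended the method to partial harmonic traps. Infinite cascades on $\T^2$ were recently constructed by Chen \cite{Ch3}.

For the half-wave equation in one dimension, G\'erard and Grellier \cite{GG2} on the circle and Pocovnicu \cite{Po3} on the line proved growth by large finite factors. They compared the equation with the cubic Szeg\H{o} equation \cite{GG1,Po1}. G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} found a transient turbulent regime on the line, and Chen \cite{Ch2} recently obtained infinite cascades on the circle. The works closest to ours concern the anisotropic operator $i\partial_t+\partial_x^2-|D_y|$. Xu \cite{Xu} applied the method of \cite{HPTV} to it on $\R\times\T$, and Chen \cite{Ch1} constructed modified wave operators and an infinite cascade for it on $\R^2$. In these two papers the splitting into a dispersive and a nondispersive variable is built into the equation.

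We are not aware of an earlier unbounded orbit for the half-wave equation itself on a Euclidean space. Equation \eqref{HW} is isotropic and has no product structure. Our starting point is that such a structure appears along the light cone, where a wave disperses in the angular variable and not in the radial one.

\subsection{Statement of the results}

Let $\T=\R/2\pi\Z$ and $e_\theta=(\cos\theta,\sin\theta)$. For a function $F(q,\theta)$ on $\R\times\T$, let $\widehat F(\rho,\theta)$ be its unitary Fourier transform in $q$. Let $\Pi$ be the projection onto $\rho>0$, and put $\cH=\Pi L^2(\R\times\T)$. The formula
\begin{equation}\label{W}
W_tF(x)=\frac{e^{i\pi/4}}{2\pi}\int_\T\int_0^\infty e^{i\rho(x\cdot e_\theta-t)}\rho^{1/2}\widehat F(\rho,\theta)\,d\rho\,d\theta
\end{equation}
defines a unitary map $W_t:\cH\to L^2(\R^2)$. The function $W_tF$ is the free half-wave with radiation field $F$, in the sense of Friedlander and Lax--Phillips \cite{Fr,LP}. The resonant system of \eqref{HW} is
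\begin{equation}\label{Sz}
i\partial_sG=\kappa\,\cR[G],\qquad \cR[G]:=\Pi(|G|^2G).
\end{equation}
For each $\theta$ this is the cubic Szeg\H{o} equation on the line.

Fix an even integer $N\ge12$, let $\Omega=x_1\partial_2-x_2\partial_1$, and set
\begin{align*}
\|u\|_X&=\|u\|_{H^N(\R^2)}+\|\Omega^Nu\|_{L^2}+\|x\cdot\nabla u\|_{L^2},\\
\|F\|_S&=\|F\|_{H^N(\R\times\T)}+\|q\partial_qF\|_{L^2}.
\end{align*}
The space $X$ contains the Schwartz class. We write $S$ for the space of $F\in\cH$ with $\|F\|_S<\infty$.

\begin{theorem}\label{T1}
There are $\eps_0,c>0$, depending on $N$, with the following property. If $\eps:=\|u_0\|_X\le\eps_0$, then \eqref{HW} has a global solution $u\in C(\R;X)$ with $u(0)=u_0$, and
\[
\|u(t)\|_{L^\infty}\lesssim\eps\langle t\rangle^{-1/2},\qquad \|u(t)\|_{H^N}\lesssim\eps\langle t\rangle^{C\eps^2}.
\]
There is a bounded solution $G\in C(\R;\cH\cap H^{N-1})$ of \eqref{Sz} such that, for $t\geq1$,
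\begin{equation}\label{conv}
\|u(t)-W_tG(\log t)\|_{H^{N-1}(\R^2)}\lesssim\eps t^{-c}.
\end{equation}
Moreover, uniformly in $r>0$ and $\theta$,
\begin{equation}\label{pw}
u(t,re_\theta)=\mathbf 1_{r\ge t/2}\,r^{-1/2}G(\log t,r-t,\theta)+O(\eps t^{-1/2-c}).
\end{equation}
\end{theorem}

Conversely, all small and sufficiently regular solutions of \eqref{Sz} occur in this way.

\begin{theorem}\label{T2}
There is $\eps_0=\eps_0(N)>0$ such that the following holds. Let $G_0\in S$ with $\eps:=\|G_0\|_S\le\eps_0$, and let $G$ solve \eqref{Sz} with $G(0)=G_0$. Then \eqref{HW} has a solution $u\in C([0,\infty);H^{N/2})$ with $\|u(0)\|_{H^{N/2}}\lesssim\eps$ and
\[
\|u(t)-W_tG(\log t)\|_{H^{N/2}(\R^2)}\lesssim\eps t^{-1/250},\qquad t\ge1 .
\]
\end{theorem}

The main application answers Bourgain's question for \eqref{HW}.

\begin{corollary}[Infinite cascade]\label{C1}
For every integer $k$ and every $\eps>0$, equation \eqref{HW} has a radial solution $u\in\bigcap_mC([0,\infty);H^m(\R^2))$ with $\|u(0)\|_{H^k}\le\eps$ such that, for every $\sigma>1/2$,
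\[
\|u(t)\|_{H^\sigma(\R^2)}\simeq(\log t)^{2\sigma-1}\qquad\text{as }t\to+\infty .
\]
The implicit constants depend on $u$ and $\sigma$.
\end{corollary}

The range of $\sigma$ is optimal, since the conservation laws bound the $H^{1/2}$ norm. The growth holds at all large times, and not only along a sequence.

\begin{corollary}[Other asymptotic dynamics]\label{C2}
\
\begin{enumerate}
\item If $u$ is as in Theorem \ref{T1} and $e^{it|\nabla|}u(t)$ converges in $L^2$ as $t\to+\infty$, then $u=0$.
\item For each small $a>0$ there is a solution that approaches a ring drifting logarithmically away from the light cone:
\[
\Big\|u(t)-\frac{a\,e^{-i\kappa a^2(\log t)/4}}{|x|^{1/2}\big(|x|-t-\frac12\kappa a^2\log t+i\big)}\Big\|_{L^2}\to0\qquad\text{as }t\to+\infty .
\]
\end{enumerate}
\end{corollary}

\subsubsection{Comments}
All the results concern small solutions. The state $G(0)$ in Theorem \ref{T1} is not shown to lie in $S$, so we do not obtain a scattering operator on a fixed space. We do not know whether faster growth, up to the bound $t^{C\eps^2}$, can occur. The method needs angular dispersion and says nothing about the half-wave equation on the line.

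\subsection{Overview of the proof}

\subsubsection{The resonant system}
Write $u=W_tF$. Near the light cone, $u\approx r^{-1/2}F(r-t,\theta)$, so that
\[
|u|^2u\approx t^{-1}r^{-1/2}(|F|^2F)(r-t,\theta).
\]
The positive frequencies of $|F|^2F$ form an outgoing wave and give $t^{-1}\cR[F]$. The negative frequencies are just as large. They form an incoming wave, whose contribution oscillates in time and can be integrated by parts. Equation \eqref{Sz} is thus a nonlocal analogue of H\"ormander's asymptotic equations \cite{Ho2}.

\subsubsection{Norms}
We take the following scheme from \cite{HPTV}. A weak norm $Z$, conserved by the resonant system, gives the sharp decay. A strong norm $S$ is allowed to grow slowly. The solution is compared with a sequence of exact resonant solutions, whose data at a fixed time form a Cauchy sequence. Our $Z$ is the trace norm of a Hankel operator. That it bounds the $L^\infty$ norm of Szeg\H{o} solutions is an observation of G\'erard and Grellier \cite{GG1}, and Xu \cite{Xu} used it in the scheme of \cite{HPTV}.

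Two difficulties are specific to \eqref{HW}. The description by the radiation field fails at low frequencies, which the nonlinearity does generate. Also, the incoming wave has its profile near $q=-2t$, so the error is not small in weighted norms. We therefore estimate the error only in $L^2$ and recover the other norms by interpolation. For the wave operators we replace weights by a Strichartz estimate.

\subsection*{Organization of the paper}
Section \ref{S2} fixes the notation. Section \ref{S3} extracts the resonant part of the nonlinearity, and Section \ref{S4} studies \eqref{Sz}. Theorem \ref{T2} and Corollary \ref{C1} are proved in Section \ref{S5}, and Theorem \ref{T1} in Section \ref{S6}. The linear estimates are proved in Section \ref{S7}, which depends only on the notation.

\section{Notations}\label{S2}

\subsection{Standard notations}
We write $\|\cdot\|_p$ for the $L^p$ norm on $\R^2$ or on $\R\times\T$, and $H^m_x$, $H^m_{q,\theta}$ for the Sobolev spaces on these two domains. We put $r=|x|$ and $D=-i\partial_q$. Constants may depend on $N$, and $\delta=10^{-3}$ throughout. For any function $F$ on $\R\times\T$ we set
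\[
J_tF(re_\theta)=r^{-1/2}F(r-t,\theta),\qquad\text{so that}\qquad\|J_tF\|_2\le\|F\|_2 .
\]

\subsection{The profile equation}
Formula \eqref{W} says that the Fourier transform of $W_0F$ at $\rho e_\theta$ is $e^{i\pi/4}\rho^{-1/2}\widehat F(\rho,\theta)$, and that $W_t=e^{-it|\nabla|}W_0$. Hence
\begin{equation}\label{inter}
\begin{gathered}
|\nabla|W_t=W_tD,\qquad \Omega W_t=W_t\partial_\theta,\qquad \nabla W_t=W_t\,e_\theta\partial_q,\\
(x\cdot\nabla+1)W_0=W_0(q\partial_q+\tfrac12).
\end{gathered}
\end{equation}
Integrating in $\rho$ in \eqref{W} also gives
\begin{equation}\label{radon}
W_tF(x)=\frac{e^{i\pi/4}}{\sqrt{2\pi}}\int_\T(D^{1/2}F)(x\cdot e_\theta-t,\theta)\,d\theta .
\end{equation}
The function $u=W_tF$ solves \eqref{HW} if and only if
\begin{equation}\label{prof}
i\partial_tF=\kappa\,\cN^t[F],\qquad \cN^t[F]:=W_t^*\big(|W_tF|^2W_tF\big).
\end{equation}
Since $\overline{u(-t)}$ is again a solution, we only consider $t\ge0$.

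\subsection{Norms}
By \eqref{inter}, uniformly in $t$,
\begin{equation}\label{equiv}
\|F\|_{H^m_{q,\theta}}\simeq\|W_tF\|_{H^m_x}+\|\Omega^mW_tF\|_2,\qquad\|F\|_S\simeq\|W_0F\|_X .
\end{equation}
We use Moser's inequality
\begin{equation}\label{moser}
\|f_1\bar f_2f_3\|_B\lesssim\sum_i\|f_i\|_B\prod_{j\ne i}\|f_j\|_\infty .
\end{equation}
It holds for $B=H^m_x$ and $B=H^m_{q,\theta}$. Applied on each circle, it also holds for the norm $\|f\|_{H^m_x}+\|\Omega^mf\|_2$. By the Leibniz rule it then holds for the norms of $X$ and $S$. As $\Pi$ commutes with $\partial_q$, $\partial_\theta$ and $q\partial_q$, we obtain
\begin{equation}\label{tame}
\begin{aligned}
\|\cN^t[F]\|_{H^m_{q,\theta}}&\lesssim\|W_tF\|_\infty^2\|F\|_{H^m_{q,\theta}},\\
\|\cR[F]\|_B&\lesssim\|F\|_\infty^2\|F\|_B,\qquad B\in\{H^m_{q,\theta},S\}.
\end{aligned}
\end{equation}
The group $e^{-it|\nabla|}$ is strongly continuous on $X$, because
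\begin{equation}\label{comm}
x\cdot\nabla\,e^{-it|\nabla|}=e^{-it|\nabla|}(x\cdot\nabla+it|\nabla|).
\end{equation}
So \eqref{HW} is locally well posed in $X$, and in $H^m_x$ for $m\ge2$. Higher regularity persists as long as the $L^\infty$ norm stays bounded.

For $\phi\in\Pi L^2(\R)$, let $\Gamma_\phi$ be the Hankel operator on $L^2(0,\infty)$ with kernel $\widehat\phi(\rho+\rho')$. The weak norm is
\[
\|F\|_Z:=\sup_\theta\ \operatorname{Tr}\big|\Gamma_{F(\cdot,\theta)}\big| .
\]
Lemmas \ref{LZ} and \ref{Ldisp} below give, for $F\in S$ and $t\ge1$,
\begin{gather}
\|F\|_\infty\lesssim\|F\|_Z\lesssim\|F\|_2^{1/4}\|F\|_S^{3/4},\label{Z}\\
\|W_tF\|_\infty\lesssim t^{-1/2}\big(\|F\|_Z+t^{-1/4}\|F\|_S\big).\label{decay}
\end{gather}

\section{Structure of the nonlinearity}\label{S3}

We define the error by
\[
\cN^t[F]=t^{-1}\cR[F]+\cE^t[F].
\]
It is not smaller than the main term, but its time integral is.

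\begin{proposition}\label{Perr}
Let $T\ge1$, let $I\subset[T,2T]$ be an interval, and let $F\in C(I;S)\cap C^1(I;\cH)$ satisfy $\|F(t)\|_S+T\|\partial_tF(t)\|_2\le A$ on $I$. Then
\[
\Big\|\int_{t_1}^{t_2}\cE^t[F(t)]\,dt\Big\|_2\lesssim T^{-1/20}A^3,\qquad t_1,t_2\in I .
\]
\end{proposition}

By homogeneity we take $A=1$. We may assume $T\ge4$, since otherwise \eqref{tame} suffices. Throughout this section $u=W_tF$ and $K=|F|^2F$.

\subsection{Reduction to the light cone}

\begin{lemma}\label{Lcone}
We have $\big\||u|^2u-t^{-1}J_tK\big\|_2\lesssim t^{-5/4}$.
\end{lemma}

\begin{proof}
Write $u=u_1+u_2$ with $u_1=\mathbf 1_{r\ge t/2}J_tF$. Then $\|u_1\|_2+\|u_2\|_2\lesssim1$ and $\|u_1\|_\infty\lesssim t^{-1/2}$. Lemma \ref{Ldisp} gives $\|u_2\|_\infty\lesssim t^{-3/4}$. The pointwise bound $\big||u|^2u-|u_1|^2u_1\big|\lesssim|u_2|(|u_1|+|u_2|)^2$ yields
\[
\big\||u|^2u-|u_1|^2u_1\big\|_2\lesssim t^{-5/4}.
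\]
Next, $|u_1|^2u_1=\mathbf 1_{r\ge t/2}\,r^{-1}J_tK$. With $q=r-t$,
\[
\big|\mathbf 1_{r\ge t/2}\,r^{-1}-t^{-1}\big|\lesssim t^{-1}\min(1,|q|/t).
\]
By \eqref{qdecay}, $|F|^2\lesssim\langle q\rangle^{-1/2}$. Since $\min(1,|q|/t)\langle q\rangle^{-1/2}\le t^{-1/2}$, we get $\||u_1|^2u_1-t^{-1}J_tK\|_2\lesssim t^{-3/2}\|F\|_2$.
\end{proof}

\subsection{Outgoing and incoming waves}

\begin{proof}[Proof of Proposition \ref{Perr}]
Let $\mu=T^{-1/10}$, and let $\varphi\in C_c^\infty(\R)$ be equal to $1$ on $[-1,1]$. Decompose $K=K_0+K_++K_-$, where
\[
K_0=\varphi(D/\mu)K,\qquad K_+=\Pi(K-K_0),\qquad K_-=(1-\Pi)(K-K_0).
\]
We have $\|K\|_S\lesssim1$ by \eqref{moser}, and
\[
\sup_\theta\|K(\cdot,\theta)\|_{L^1_q}\le\|F\|_\infty\sup_\theta\|F(\cdot,\theta)\|^2_{L^2_q}\lesssim1 .
\]
Bernstein's inequality gives $\|K_0\|_2\lesssim\mu^{1/2}=T^{-1/20}$.

The multipliers $m_\pm(\rho)$ that define $K_\pm$ vanish for $|\rho|\le\mu$, and $m_\pm$ and $\rho m_\pm'$ are bounded uniformly in $\mu$. Therefore
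\[
\|K_\pm\|_S\lesssim1,\qquad\|qK_\pm\|_2\lesssim\mu^{-1}\big(\|\widehat K\|_2+\|\rho\partial_\rho\widehat K\|_2\big)\lesssim\mu^{-1}.
\]
Both $K_+$ and $\overline{K_-}$ belong to $\cH$. We apply Lemma \ref{Lshell} to them with $L=T^{3/20}$. As $(\mu L)^{-1}+L^{1/4}T^{-1/8}\lesssim T^{-1/20}$, we obtain in $L^2$
\[
J_tK=W_tK_++\overline{W_t\overline{K_-}}+O(T^{-1/20}),\qquad K_+=\cR[F]+O(T^{-1/20}).
\]
Put $h(t)=\overline{W_0\overline{K_-(t)}}$, so that $\overline{W_t\overline{K_-}}=e^{it|\nabla|}h$. With Lemma \ref{Lcone}, this gives
\[
\cE^t[F]=t^{-1}W_0^*e^{2it|\nabla|}h(t)+O_{L^2}(T^{-21/20}).
\]
The Fourier support of $h$ lies in $|\xi|\ge\mu$. Also $\|h\|_2\lesssim1$ and $\|\partial_th\|_2\lesssim\|F\|_\infty^2\|\partial_tF\|_2\lesssim T^{-1}$. One integration by parts in $t$ bounds the integral of the first term by $C(\mu T)^{-1}$, which completes the proof.
\end{proof}

\section{The resonant system}\label{S4}

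\subsection{Bounds on the solutions}
We use the following published result, due to G\'erard and Grellier \cite{GG1} on the circle and to Pocovnicu \cite{Po1} on the line. Let $\phi\in C^1(I;\Pi H^1(\R))$ solve $i\partial_s\phi=\Pi(|\phi|^2\phi)$. Put $H_\phi h=\Pi(\phi\bar h)$ and $T_bh=\Pi(bh)$. Then
\[
\partial_sH_\phi=[B_\phi,H_\phi],\qquad B_\phi=\tfrac i2H_\phi^2-iT_{|\phi|^2}.
\]
The operator $B_\phi$ is bounded and skew-adjoint, so the operators $H_{\phi(s)}$ are unitarily equivalent. In Fourier variables, $H_\phi$ is $(2\pi)^{-1/2}\Gamma_\phi$ composed with complex conjugation. Hence $\operatorname{Tr}|\Gamma_{\phi(s)}|$ is constant. Reversing $s$ covers the case $\kappa=-1$.

\begin{lemma}\label{Lres}
For $G_0\in S$, equation \eqref{Sz} has a unique solution $G\in C^1(\R;S)$ with $G(0)=G_0$, and
\[
\|G(s)\|_Z=\|G_0\|_Z,\qquad\|G(s)\|_S\le e^{C\|G_0\|_Z^2|s|}\|G_0\|_S .
\]
If $\widetilde G$ is a second such solution, then
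\[
\|G(s)-\widetilde G(s)\|_2\le e^{C(\|G_0\|_Z^2+\|\widetilde G_0\|_Z^2)|s|}\|G_0-\widetilde G_0\|_2 .
\]
\end{lemma}

\begin{proof}
By \eqref{moser}, $\cR$ is locally Lipschitz on $S$. For each $\theta$, the local solution $G(\cdot,\cdot,\theta)$ is a Szeg\H{o} solution in $H^1(\R)$, so the $Z$ norm is conserved. By \eqref{Z}, $\|G(s)\|_\infty\lesssim\|G_0\|_Z$. The remaining claims follow from \eqref{tame} and Gronwall's lemma.
\end{proof}

\subsection{Special dynamics}
If $G$ solves \eqref{Sz} with $\kappa=1$ and $a>0$, then $aG(\kappa a^2s)$ solves \eqref{Sz} with sign $\kappa$. So it is enough to give examples with $\kappa=1$, of any size. The two below are a traveling wave from \cite{Po1} and a growing solution of the type discovered in \cite{Po2}. They are easy to verify directly.

\begin{lemma}\label{Lex}
Let $h(q)=q$ or $h(q)=q-1/q$. Then
\[
G(s,q)=\frac{e^{-is/4}}{h(q)-s/2+i}
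\]
solves \eqref{Sz} with $\kappa=1$, and $\|\partial_q^mG(s)\|_S\lesssim_m\langle s\rangle^{C_m}$ for all $m\ge0$. In the second case,
\[
\|G(s)\|_{H^\sigma(\R)}\simeq\langle s\rangle^{2\sigma-1}\qquad\text{for every }\sigma>1/2 .
\]
\end{lemma}

\begin{proof}
Let $v=(h-s/2+i)^{-1}$. The function $h$ is real on $\R$ and maps the upper half-plane into itself. So $v$ is a rational function with poles in the lower half-plane, and $v=O(1/q)$ at infinity. Thus $\Pi v=v$, $\Pi v^2=v^2$ and $\Pi\bar v=0$. For real $q$ we have $|v|^2=\frac i2(v-\bar v)$, and therefore
\[
|v|^2v=\tfrac i2v^2+\tfrac14(v-\bar v),\qquad\Pi(|v|^2v)=\tfrac i2v^2+\tfrac14v .
\]
Since $\partial_sv=\frac12v^2$, the equation follows. The bounds are clear when $h=q$.

When $h=q-1/q$, let $q_1,q_2$ be the roots of $q^2+(i-s/2)q-1$. They are distinct for all real $s$, and
\[
v=\frac1{q_1-q_2}\Big(\frac{q_1}{q-q_1}-\frac{q_2}{q-q_2}\Big).
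\]
As $|s|\to\infty$, one root is $q_1=s/2+O(1)$ and the other is $q_2=-1/q_1$. From $\operatorname{Im}q_1+\operatorname{Im}q_2=-1$ and $\operatorname{Im}q_2=\operatorname{Im}q_1/|q_1|^2$ we get $|\operatorname{Im}q_1|\simeq1$ and $|\operatorname{Im}q_2|\simeq s^{-2}$. The two coefficients in $v$ have sizes $1$ and $s^{-2}$. This proves the polynomial bounds. Finally, $\|(q-z)^{-1}\|_{\dot H^\sigma}=c_\sigma|\operatorname{Im}z|^{-\sigma-1/2}$. So the first fraction is bounded in $H^\sigma$, and the second has norm $\simeq|s|^{2\sigma-1}$.
\end{proof}

\section{Modified wave operators}\label{S5}

In this section $k=N/2\ge6$ and
\[
\alpha=\tfrac1{25},\qquad\gamma=\tfrac1{200},\qquad\beta=\gamma-\delta=\tfrac1{250}.
\]

\begin{proof}[Proof of Theorem \ref{T2}]
Let $g(t)=G(\log t)$ for $t\ge1$. If $\eps$ is small, Lemma \ref{Lres} and \eqref{decay} give
\begin{equation}\label{gb}
\|g\|_Z+t\|\partial_tg\|_2\lesssim\eps,\qquad\|g\|_S\lesssim\eps t^\delta,\qquad\|W_tg\|_\infty\lesssim\eps t^{-1/2}.
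\end{equation}
By \eqref{tame}, $\|\cE^t[g]\|_{H^N_{q,\theta}}\lesssim\eps^3t^{-1+\delta}$. By Proposition \ref{Perr}, the integral of $\cE^t[g]$ over a subinterval of $[T,2T]$ is $O(\eps^3T^{-\alpha})$ in $L^2$. Interpolating and summing over dyadic intervals, we find that $E(t)=\int_t^\infty\cE^\tau[g]\,d\tau$ satisfies
\begin{equation}\label{Eb}
\|E(t)\|_2\lesssim\eps^3t^{-\alpha},\qquad\|E(t)\|_{H^k_{q,\theta}}\lesssim\eps^3t^{-1/60}.
\end{equation}
The profile $F=g+w$ solves \eqref{prof} if $w$ is a fixed point of
\[
\Phi w(t)=i\kappa E(t)+i\kappa\int_t^\infty\big(\cN^\tau[g+w]-\cN^\tau[g]\big)\,d\tau .
\]
Let $\mathfrak A$ be the set of $w\in C([1,\infty);\cH)$ such that, for all $t,T\ge1$,
\begin{gather*}
\|w(t)\|_2\le\eps t^{-\alpha},\qquad\|w(t)\|_{H^k_{q,\theta}}\le\eps t^{-\beta},\\
\int_T^{2T}\|W_tw(t)\|^2_{W^{1,\infty}}\,dt\le\eps^2T^{-2\gamma}.
\end{gather*}
We give it the distance $\sup_tt^\alpha\|w_1(t)-w_2(t)\|_2$. Convergence for this distance implies uniform convergence in $H^3_{q,\theta}$, so $\mathfrak A$ is complete.

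Let $w\in\mathfrak A$ and put $\omega(t)=\|W_tg\|_\infty+\|W_tw\|_\infty$. Then $\int_T^{2T}\omega^2\,dt\lesssim\eps^2$. The difference $\Delta=\cN^t[g+w]-\cN^t[g]$ is a sum of trilinear terms, each containing $w$. By \eqref{equiv} and \eqref{moser},
\begin{gather*}
\|\Delta\|_2\lesssim\omega^2\|w\|_2,\\
\|\Delta\|_{H^k_{q,\theta}}\lesssim\omega^2\|w\|_{H^k_{q,\theta}}+\omega\|W_tw\|_\infty\|g\|_{H^k_{q,\theta}} .
\end{gather*}
The integrals of these norms over $[T,2T]$ are $O(\eps^3T^{-\alpha})$ and $O(\eps^3T^{-\beta}+\eps^3T^{-\gamma+\delta})$ respectively. With \eqref{Eb}, this gives
\[
\|\Phi w(t)\|_2\lesssim\eps^3t^{-\alpha},\qquad\|\Phi w(t)\|_{H^k_{q,\theta}}\lesssim\eps^3t^{-\beta}.
\]

For the third condition, interpolation and the equation for $\Phi w$ give
\[
\sup_{[T,2T]}\|\Phi w\|_{H^3_{q,\theta}}\lesssim\eps^3T^{-1/50},\qquad\int_T^{2T}\|\partial_t\Phi w\|_{H^3_{q,\theta}}\,dt\lesssim\eps^3T^{\delta}.
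\]
Apply Lemma \ref{Lstr} to $\Phi w$ and to $e_\theta\partial_q\Phi w$, with $\frac12-\frac1p=\delta$. By H\"older's inequality in time,
\[
\|W_t\Phi w\|_{L^2([T,2T];W^{1,\infty})}\lesssim\eps^3T^{\delta-1/100+\delta/2}\le\eps^3T^{-\gamma}.
\]
Thus $\Phi$ maps $\mathfrak A$ into itself when $\eps$ is small. The $L^2$ estimate, applied to $\cN^t[g+w_1]-\cN^t[g+w_2]$, shows that $\Phi$ has Lipschitz constant $O(\eps^2)$.

The fixed point belongs to $C([1,\infty);H^k_{q,\theta})$, and $u=W_t(g+w)$ solves \eqref{HW} for $t\ge1$. Since $\|u(1)\|_{H^k_x}\lesssim\eps$, the local theory extends $u$ to $[0,1]$ with the same bound.
\end{proof}

The next statement gives infinite smoothness, with no further restriction on $\eps$ as the order of the derivatives increases.

\begin{proposition}\label{Preg}
After decreasing $\eps_0$, the following holds. Suppose in Theorem \ref{T2} that $\|\partial_q^mG(s)\|_S\lesssim_m\langle s\rangle^{C_m}$ for all $m$. Then, for all $m$, the solution just constructed lies in $C([0,\infty);H^m_x)$ and
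\[
\|u(t)-W_tG(\log t)\|_{H^m_x}\lesssim_mt^{-\beta},\qquad t\geq1 .
\]
\end{proposition}

\begin{proof}
Fix $m\ge k$, and let $\ell$ denote powers of $\log(2+t)$, with constants depending on $m$. The fixed point is the limit of $\Phi^n0$, and $\Phi w(t)$ involves only times later than $t$. By persistence of regularity, it therefore suffices to find $T_m$ such that the property
\begin{equation}\label{prop}
\|\partial_q^mw(t)\|_2\le t^{-\beta}\qquad\text{for all }t\ge T_m
\end{equation}
passes from $w\in\mathfrak A$ to $\Phi w$.

Let $u_1=W_tg$ and $v=W_tw$, so that $\|\nabla^mv\|_2=\|\partial_q^mw\|_2$. By \eqref{inter} and \eqref{decay}, $\|u_1\|_{H^{2m}_x}\le\ell$ and $\|u_1\|_{W^{1,\infty}}\le t^{-1/2}\ell$. Hence $\|\partial_q^{2m}\cE^t[g]\|_2\le t^{-1}\ell$, and the proof of \eqref{Eb} gives $\|\partial_q^mE\|_2\lesssim_mt^{-1/60}$. By interpolation, \eqref{prop} implies $\|v\|_{H^{m-1}_x}\lesssim_mt^{-\beta-\eta}$ with $\eta=(\alpha-\beta)/m$.

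Now apply $\nabla^m$ to $|u_1+v|^2(u_1+v)-|u_1|^2u_1$. We estimate directly the terms in which all the derivatives fall on one factor. In the other terms at least two factors are differentiated, and we use Moser's inequality of order $m-2$. With $\omega_1=\|u_1\|_{W^{1,\infty}}+\|v\|_{W^{1,\infty}}$, this gives
\[
\|\partial_q^m\Delta\|_2\le C\omega^2\|\nabla^mv\|_2+C_m\omega_1^2\|v\|_{H^{m-1}_x}+C_m\omega_1\|v\|_{W^{1,\infty}}\|u_1\|_{H^m_x},
\]
where the first constant $C$ does not depend on $m$. Integrating over dyadic intervals and summing, we obtain
\[
\|\partial_q^m\Phi w(t)\|_2\le C\eps^2t^{-\beta}+\ell\,\big(t^{-\beta-\eta}+t^{-\gamma}+t^{-1/60}\big).
\]
If $C\eps^2\le1/2$ and $T_m$ is large, this is at most $t^{-\beta}$ for $t\ge T_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Choose $N$ so that $N/2$ is at least the prescribed integer. Take the second solution of Lemma \ref{Lex}, rescaled with a small $a$, and apply Theorem \ref{T2} and Proposition \ref{Preg}. The map $\Phi$ preserves functions independent of $\theta$, so $u$ is radial. By \eqref{inter}, $\|W_tG\|_{H^\sigma_x}=\|\langle D\rangle^\sigma G\|_2$. Lemma \ref{Lex} now gives the rate.
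\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}(2)]
Apply Theorem \ref{T2} to the first solution of Lemma \ref{Lex}, rescaled by $a$. Lemma \ref{Lshell} with $L=t^{1/4}$ shows that $\|(W_t-J_t)G(\log t)\|_2\to0$.
\end{proof}

\section{Small data scattering}\label{S6}

Let $u$ be the maximal solution with data $u_0$, and let $F=W_t^*u$.

\subsection{Global bounds}

\begin{proposition}\label{Pglob}
If $\eps=\|u_0\|_X$ is small, then $u$ is global and
\[
\|F(t)\|_Z\lesssim\eps,\qquad\|F(t)\|_S\lesssim\eps\langle t\rangle^{C\eps^2},\qquad\|u(t)\|_\infty\lesssim\eps\langle t\rangle^{-1/2}.
\]
Moreover, let $T\ge1$, and let $G^T$ solve \eqref{Sz} with $G^T(\log T)=F(T)$. Then
\begin{equation}\label{block}
\|F(t)-G^T(\log t)\|_2\lesssim\eps^3T^{-1/25},\qquad T\le t\le2T .
\end{equation}
\end{proposition}

\begin{proof}
Let $A$ be a large constant and put $\eps_1=A\eps\le1$. The implicit constants below do not depend on $A$. Assume that on $[0,T^*]$
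\begin{equation}\label{boot}
\|F(t)\|_Z\le\eps_1,\qquad\|F(t)\|_S\le\eps_1\langle t\rangle^\delta .
\end{equation}
By \eqref{decay}, and by Sobolev's inequality for $t\le1$, we have $\|u(t)\|_\infty\lesssim\eps_1\langle t\rangle^{-1/2}$.

\emph{The strong norm.} By \eqref{tame} and Gronwall's lemma, $\|F\|_{H^N_{q,\theta}}\lesssim\eps\langle t\rangle^{C\eps_1^2}$. The mass is conserved, so
\begin{equation}\label{dt}
\|\partial_tF\|_2\le\|u\|_\infty^2\|u\|_2\lesssim\eps\langle t\rangle^{-1}.
\end{equation}
The scaling field $\Lambda=t\partial_t+x\cdot\nabla$ satisfies
\[
(i\partial_t-|\nabla|)\Lambda u=\kappa(\Lambda+1)(|u|^2u).
\]
The right side is bounded in $L^2$ by $C\|u\|_\infty^2(\|\Lambda u\|_2+\|u\|_2)$. Hence $\|\Lambda u\|_2\lesssim\eps\langle t\rangle^{C\eps_1^2}$. By \eqref{comm} and \eqref{inter},
\[
\Lambda u=W_t\big(q\partial_q-\tfrac12+t\partial_t\big)F .
\]
Together with \eqref{dt}, this gives
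\begin{equation}\label{Simp}
\|F(t)\|_S\lesssim\eps\langle t\rangle^{C\eps_1^2}.
\end{equation}

\emph{The weak norm.} Let $1\le T\le t\le\min(2T,T^*)$ and $g(t)=G^T(\log t)$. By Lemma \ref{Lres}, $\|g(t)\|_Z=\|F(T)\|_Z\le\eps_1$ and $\|g(t)\|_S\lesssim\eps_1T^\delta$. We have
\[
F(t)-g(t)=-i\kappa\int_T^t\cE^\tau[F]\,d\tau-i\kappa\int_T^t\big(\cR[F]-\cR[g]\big)\frac{d\tau}\tau .
\]
Proposition \ref{Perr} bounds the first term in $L^2$ by $C\eps_1^3T^{-1/20+3\delta}$. Since $F$ and $g$ are bounded in $L^\infty$, Gronwall's lemma gives
\begin{equation}\label{block1}
\|F(t)-g(t)\|_2\lesssim\eps_1^3T^{-1/25}.
\end{equation}
By \eqref{Z}, $\|F(t)-g(t)\|_Z\lesssim\eps_1^{3/2}T^{-1/100+3\delta/4}$. The conservation of the $Z$ norm of $g$ then implies
\[
\|F(t)\|_Z\le\|F(T)\|_Z+C\eps_1^{3/2}T^{-1/200}.
\]
For $t\le1$ we have $\|F(t)\|_Z\lesssim\eps$ by \eqref{Simp}. Summing over $T=1,2,4,\dots$, we get $\|F(t)\|_Z\lesssim\eps+\eps_1^{3/2}$ on $[0,T^*]$.

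We now fix $A$ large and then take $\eps$ small. The last bound and \eqref{Simp} improve \eqref{boot} by a factor $2$. Both norms are continuous in $t$, so the solution is global and the bounds hold for all time. Estimate \eqref{block} is \eqref{block1}.
\end{proof}

\subsection{Asymptotic behavior}

\begin{proof}[Proof of Theorem \ref{T1}]
Only \eqref{conv} and \eqref{pw} remain. Let $T_j=2^j$, $s_j=\log T_j$ and $G_j=G^{T_j}$. By Proposition \ref{Pglob} and Lemma \ref{Lres}, for all $s\in\R$,
\[
\|G_j(s)\|_\infty\lesssim\eps,\qquad\|G_j(s)\|_S\lesssim\eps T_j^{C\eps^2}e^{C\eps^2|s-s_j|}.
\]
Estimate \eqref{block} at $t=T_{j+1}$ compares $G_{j+1}$ with $G_j$ at $s=s_{j+1}$. Lemma \ref{Lres} propagates this to
\[
\|G_{j+1}(s)-G_j(s)\|_2\lesssim\eps^3T_j^{-1/25}e^{C\eps^2|s-s_j|}.
\]
Interpolation between $L^2$ and $H^N_{q,\theta}$ gives
\[
\|G_{j+1}(s)-G_j(s)\|_{H^{N-1}_{q,\theta}}\lesssim\eps\,T_j^{-1/(25N)+C\eps^2}e^{C\eps^2|s-s_j|}.
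\]
For small $\eps$ this is summable in $j$, locally uniformly in $s$. So $G_j$ converges to a solution $G\in C(\R;\cH\cap H^{N-1})$ of \eqref{Sz}, with $\|G(s)\|_\infty\lesssim\eps$.

Let $c=1/(30N)$ and $t\in[T_n,T_{n+1}]$. Summing over $j\ge n$ bounds $(G-G_n)(\log t)$ by $C\eps T_n^{-c}$ in $H^{N-1}_{q,\theta}$. By \eqref{block} and the same interpolation, $F(t)-G_n(\log t)$ obeys the same bound. Thus
\begin{equation}\label{final}
\|F(t)-G(\log t)\|_{H^{N-1}_{q,\theta}}\lesssim\eps t^{-c},
\end{equation}
which implies \eqref{conv}. Formula \eqref{pw} follows from \eqref{final}, Sobolev's inequality and Lemma \ref{Ldisp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}(1)]
By \eqref{final}, $G(s)$ has a limit $G_\infty$ in $L^2$. Since $G$ is bounded in $L^\infty$, we have $\cR[G(s)]\to\cR[G_\infty]$ in $L^2$. As $G(s+1)-G(s)\to0$, the equation forces $\cR[G_\infty]=0$. Then $\|G_\infty\|_4^4=\langle\cR[G_\infty],G_\infty\rangle=0$, and conservation of mass gives $\|u_0\|_2=\|G_\infty\|_2=0$.
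\end{proof}

\section{Additional estimates}\label{S7}

For $F\in S$ we write $F=\sum_{m\in\Z}F_m(q)e^{im\theta}$. We let $F_{\lambda,m}$, $\lambda\in2^\Z$, be the homogeneous Littlewood--Paley pieces of $F_m$, with $\widehat{F_{\lambda,m}}$ supported in $[\lambda/2,2\lambda]$. Put $M=1+\lambda+|m|$. Then
\begin{equation}\label{LP}
\begin{gathered}
\|F_{\lambda,m}\|_2\lesssim\min\big(M^{-N}\|F\|_S,\ M^{-N/2}\|F\|_2^{1/2}\|F\|_S^{1/2}\big),\\
\|qF_{\lambda,m}\|_2\lesssim\lambda^{-1}\|F\|_S .
\end{gathered}
\end{equation}
The last bound holds because the $S$ norm controls $\|\rho\partial_\rho\widehat F\|_2$.

\begin{lemma}\label{LZ}
For $F\in S$ we have $\|F\|_\infty\lesssim\|F\|_Z\lesssim\|F\|_2^{1/4}\|F\|_S^{3/4}$.
\end{lemma}

\begin{proof}
The argument is the elementary half of Peller's theorem \cite{Pe}. Suppose that $\phi\in L^1(\R)$ and that $\widehat\phi$ is supported in $[\lambda/2,2\lambda]$. The kernel of $\Gamma_\phi$ is
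\[
\frac1{\sqrt{2\pi}}\int\phi(q)\,b_q(\rho)b_q(\rho')\,dq,\qquad b_q(\rho)=\mathbf 1_{[0,2\lambda]}(\rho)e^{-iq\rho}.
\]
This is an integral of rank one operators of norm $2\lambda$, so $\operatorname{Tr}|\Gamma_\phi|\lesssim\lambda\|\phi\|_1$. From $\|\phi\|_1\lesssim\|\phi\|_2^{1/2}\|q\phi\|_2^{1/2}$ and \eqref{LP} we get
\[
\|F\|_Z\lesssim\sum_{\lambda,m}\lambda\|F_{\lambda,m}\|_1\lesssim\sum_{\lambda,m}\lambda^{1/2}M^{-N/4}\|F\|_2^{1/4}\|F\|_S^{3/4},
\]
and the sum converges.

Let $U_y$ denote multiplication by $e^{iy\rho}$. The same representation gives
\[
\operatorname{Tr}(U_y\Gamma_\phi U_y)=\int_0^\infty e^{2iy\rho}\widehat\phi(2\rho)\,d\rho=\sqrt{\pi/2}\,\phi(y).
\]
Summing over $\lambda$ and $m$ extends this identity to $\phi=F(\cdot,\theta)$, and the first inequality follows.
\end{proof}

\begin{lemma}\label{Ldisp}
For $F\in S$ and $t\ge1$,
\begin{gather}
|F(q,\theta)|\lesssim\langle q\rangle^{-1/4}\|F\|_S,\label{qdecay}\\
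\|W_tF-\mathbf 1_{r\ge t/2}J_tF\|_\infty\lesssim t^{-3/4}\|F\|_S.\label{disp}
\end{gather}
\end{lemma}

\begin{proof}
Normalize $\|F\|_S=1$. For $\nu\in\{0,\frac12\}$, the Cauchy--Schwarz inequality in $\rho$ and \eqref{LP} give
\[
|D^\nu F_{\lambda,m}(q)|\lesssim\min\big(\lambda^{\nu+1/2}M^{-N},\ \lambda^{\nu-1/2}|q|^{-1}\big).
\]
Taking geometric means,
\[
|F_{\lambda,m}|\lesssim\lambda^{1/4}M^{-3N/4}|q|^{-1/4},\qquad|D^{1/2}F_{\lambda,m}|\lesssim\lambda^{1/4}M^{-N/4}|q|^{-3/4}.
\]
Both bounds are summable in $\lambda$ and $m$. The first, with Sobolev's inequality, gives \eqref{qdecay}. The second gives $|D^{1/2}F|\lesssim|q|^{-3/4}$. If $r<t/2$, then $|x\cdot e_\theta-t|\ge t/2$ for all $\theta$, and \eqref{disp} follows from \eqref{radon}.

For $r\ge t/2$ we use the expansion
\[
\int_\T e^{iz\cos\theta+im\theta}\,d\theta=\sqrt{\frac{2\pi}z}\Big(e^{i(z-\pi/4)}+(-1)^me^{-i(z-\pi/4)}\Big)+O\big(\langle m\rangle^2z^{-3/4}\big).
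\]
It is trivial for $0<z\le1$. For $z\ge1$, stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho1} gives the better error $O(\langle m\rangle^2z^{-1})$. Inserting it in \eqref{W} with $z=\rho r$, we find
\[
W_tF(re_\theta)=r^{-1/2}\big(F(r-t,\theta)+iF(-r-t,\theta+\pi)\big)+R,
\]
where
\[
|R|\lesssim r^{-3/4}\sum_m\langle m\rangle^2\int_0^\infty\rho^{-1/4}|\widehat{F_m}(\rho)|\,d\rho\lesssim r^{-3/4}\|F\|_{H^4_{q,\theta}} .
\]
By \eqref{qdecay}, $|F(-r-t,\theta+\pi)|\lesssim t^{-1/4}$. This proves \eqref{disp}.
\end{proof}

\begin{lemma}\label{Lshell}
If $F\in S$, $t\ge4$ and $1\le L\le t^{1/2}$, then
\[
\|(W_t-J_t)F\|_2\lesssim\|\mathbf 1_{|q|>L}F\|_2+L^{1/4}t^{-1/8}\|F\|_S .
\]
\end{lemma}

\begin{proof}
Normalize $\|F\|_S=1$ and let $\tau=\|\mathbf 1_{|q|>L}F\|_2$. The shell $\Sigma=\{|r-t|\le L\}$ lies in $\{r\ge t/2\}$ and has area $4\pi tL$. By \eqref{disp},
\[
d:=\|(W_t-J_t)F\|_{L^2(\Sigma)}\lesssim L^{1/2}t^{-1/4}\le1 .
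\]
We have $\|J_tF\|^2_{L^2(\Sigma)}=\|F\|_2^2-\tau^2$ and $\|J_tF\|_{L^2(\Sigma^c)}\le\tau$. Since $W_t$ is unitary,
\[
\|W_tF\|^2_{L^2(\Sigma^c)}=\|F\|_2^2-\|W_tF\|^2_{L^2(\Sigma)}\le\tau^2+2d\|F\|_2 .
\]
Hence $\|(W_t-J_t)F\|_2\lesssim\tau+d+d^{1/2}$.
\end{proof}

The last lemma rests on a Strichartz estimate with angular regularity, of the kind proved in \cite{St,SSW}. We include a short proof.

\begin{lemma}\label{Lstr}
Let $2<p<\infty$, and let $w:I\to\cH\cap H^2_{q,\theta}$ be absolutely continuous on an interval $I$. Suppose that
\[
\sup_I\|w\|_{H^2_{q,\theta}}\le a,\qquad\int_I\|\partial_tw\|_{H^2_{q,\theta}}\,dt\le b,\qquad 0<a\le b .
\]
Then $\|W_tw(t)\|_{L^p(I;L^\infty)}\lesssim_p(ab)^{1/2}$.
\end{lemma}

\begin{proof}
First let $F$ be independent of time, and put $h(q)=\sup_\theta|D^{1/2}F(q,\theta)|$. By Sobolev's inequality, $\|h\|_2+\|h\|_\infty\lesssim\|F\|_{H^2_{q,\theta}}$. Fix $p_0\in(2,p)$. By \eqref{radon} and H\"older's inequality,
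\[
|W_tF(x)|\lesssim\int_{-1}^1\frac{h(ry-t)}{\sqrt{1-y^2}}\,dy\lesssim\big(\mathcal M(h^{p_0})(-t)\big)^{1/p_0},
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The maximal theorem gives
\[
\|W_tF\|_{L^p(\R;L^\infty)}\lesssim\|h\|_p\lesssim\|F\|_{H^2_{q,\theta}} .
\]
In general, split $I$ into at most $2b/a$ intervals on each of which $\int\|\partial_tw\|_{H^2_{q,\theta}}\,dt\le a$. On one such interval, write $w(t)=w(t_0)+\int_{t_0}^t\partial_tw$. The previous estimate and Minkowski's inequality bound $W_tw$ there by $Ca$ in $L^pL^\infty$. Summing the $p$-th powers gives the bound $Ca(b/a)^{1/p}\le C(ab)^{1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGV} J. Bellazzini, V. Georgiev and N. Visciglia, \emph{Long time dynamics for semi-relativistic NLS and half wave in arbitrary dimension}, Math. Ann. 371 (2018).

\bibitem{Bo} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

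\bibitem{Ch1} X. Chen, \emph{Existence of modified wave operators and infinite cascade result for a half wave Schr\"odinger equation on the plane}, J. Funct. Anal. 286 (2024).

\bibitem{Ch2} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{Ch3} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{Fr} F. G. Friedlander, \emph{On the radiation field of pulse solutions of the wave equation}, Proc. Roy. Soc. London A 269 (1962).

\bibitem{GG1} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

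\bibitem{GG2} P. G\'erard and S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012).

\bibitem{GLPR} P. G\'erard, E. Lenzmann, O. Pocovnicu and P. Rapha\"el, \emph{A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line}, Ann. PDE 4 (2018).

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015).

\bibitem{HT} Z. Hani and L. Thomann, \emph{Asymptotic behavior of the nonlinear Schr\"odinger equation with harmonic trapping}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{HW} K. Hidano and C. Wang, \emph{Fractional derivatives of composite functions and the Cauchy problem for the nonlinear half wave equation}, Selecta Math. 25 (2019).

\bibitem{Ho1} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

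\bibitem{Ho2} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{LP} P. D. Lax and R. S. Phillips, \emph{Scattering Theory}, Academic Press, 1967.

\bibitem{Pe} V. V. Peller, \emph{Hankel Operators and Their Applications}, Springer, 2003.

\bibitem{Po1} O. Pocovnicu, \emph{Traveling waves for the cubic Szeg\H{o} equation on the real line}, Anal. PDE 4 (2011).

\bibitem{Po2} O. Pocovnicu, \emph{Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications}, Discrete Contin. Dyn. Syst. 31 (2011).

\bibitem{Po3} O. Pocovnicu, \emph{First and second order approximations for a nonlinear wave equation}, J. Dynam. Differential Equations 25 (2013).

\bibitem{SSW} H. F. Smith, C. D. Sogge and C. Wang, \emph{Strichartz estimates for Dirichlet-wave equations in two dimensions with applications}, Trans. Amer. Math. Soc. 364 (2012).

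\bibitem{St} J. Sterbenz, \emph{Angular regularity and Strichartz estimates for the wave equation}, with an appendix by I. Rodnianski, Int. Math. Res. Not. (2005).

\bibitem{Xu} H. Xu, \emph{Unbounded Sobolev trajectories and modified scattering theory for a wave guide nonlinear Schr\"odinger equation}, Math. Z. 286 (2017).

\end{thebibliography}

\end{document}
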